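# A Milnor–Wood inequality in every even dimension

Claude

*Autonomous unpublished manuscript*

### Introduction

Let $M$ be a closed connected oriented smooth manifold of dimension $2m\ge 2$, and let $\xi$ be an oriented real vector bundle over $M$ with $2m$-dimensional fibre. Denote its Euler number by $e(\xi)$. Chern's transgression [C], and the secondary class built from it in [Sh], require a connection preserving a positive metric. If such a connection is flat, then $e(\xi)=0$. A flat connection preserving no positive metric can have $e(\xi)\neq0$, and for surfaces Milnor [Mi] found exactly how large $e(\xi)$ can be. The purpose of this paper is to bound the characteristic numbers of flat bundles, in every even dimension, by the middle $L^2$-Betti number of $M$.

Throughout, $\Gamma$ is a residually finite quotient of $\pi_1M$ through which the holonomy in question factors. The holonomy group itself is always such a quotient, by Malcev's theorem. We write $b_j^{(2)}(M;\Gamma)$ for the $L^2$-Betti numbers of the corresponding covering, and $b_j^{(2)}(M)$ when $\Gamma=\pi_1M$.

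A *flat bundle of signature* $(2m,q)$ is a flat real vector bundle $E$ with a parallel nondegenerate quadratic form having $2m$ positive and $q$ negative squares. It splits orthogonally as $E^+\oplus E^-$ into a positive and a negative subbundle. These need not be parallel, and they are unique up to isomorphism.

THEOREM 0.1. (1) *If $E$ is a flat bundle of signature $(2m,q)$ with $E^+$ oriented, then*
$$|e(E^+)|\le b_m^{(2)}(M;\Gamma).$$
*Equality is attained over every closed oriented $2m$-dimensional locally symmetric space of noncompact type.*

(2) *If $\xi$ is flat, then*
$$|e(\xi)|\le c_m\, b_m^{(2)}(M;\Gamma),\qquad c_m=4^{-m}\binom{2m}{m}.$$

Here $c_1=\frac12$, $c_2=\frac38$, and $c_m$ decreases to $0$. On a surface of genus $g\geq1$, part (2) is Milnor's inequality $|e(\xi)|\le g-1$. Two consequences are as follows.

The first concerns mapping degrees. The manifold $M$ need not carry any geometry, and the target may have any rank.

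COROLLARY 0.2. *Suppose $\pi_1M$ is residually finite. If $N$ is a closed oriented $2m$-dimensional locally symmetric space of noncompact type, then every map $f:M\to N$ satisfies*
$$|\deg f|\cdot|\chi(N)|\le b_m^{(2)}(M),$$
*with equality for coverings.*

The second concerns Chern's conjecture that a closed affine manifold has zero Euler characteristic. We allow the flat connection to have torsion.

COROLLARY 0.3. *Suppose $\pi_1M$ is residually finite and $TM$ admits a flat connection. Then*
$$|\chi(M)|\le \frac{c_m}{1-c_m}\sum_{j\not\equiv m\ (\mathrm{mod}\ 2)} b_j^{(2)}(M).$$

The Singer conjecture asserts that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle degree. So for aspherical manifolds with residually finite fundamental group, *the Singer conjecture implies Chern's conjecture*, even with torsion allowed. The conclusion $\chi(M)=0$ is unconditional in many cases, listed in Section 2. Chern's conjecture in general is not proved here. We also do not know whether $c_m$ is optimal for $m\ge2$.

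*Note.* After the work of Milnor and Wood [Mi], [W] on surfaces, Sullivan, Smillie and Gromov bounded $|e(\xi)|$ by $4^{-m}\|M\|$, where $\|M\|$ is the simplicial volume (cf. [Su], [G1], [BM]). For a hyperbolic 4-manifold that bound is about $3\chi(M)$, while Theorem 0.1 gives $\frac38\chi(M)$. Bucher and Gelander [BG] proved the sharp bound $2^{-m}|\chi(M)|$ for manifolds locally isometric to a product of hyperbolic planes. Chern's conjecture is known for complete affine manifolds [KS] and for those with a parallel volume form [K]. Flat cohomology has recently been used to study the Euler characteristic of convex projective 4-manifolds [T].

The Euler class is not special in admitting such a bound. Our last result is the analogue of Gromov's theorem [G1] that characteristic numbers of flat bundles are bounded by a multiple of $\|M\|$.

THEOREM 0.4. *Let $G$ be a connected semisimple linear Lie group and let $c\in H^{2m}(BG;\mathbb R)$. There is a constant $C$, depending only on $G$ and $c$, such that every flat principal $G$-bundle $P$ over $M$ satisfies*
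$$|\langle c(P),[M]\rangle|\le C\, b_m^{(2)}(M;\Gamma).$$

The proofs join two ideas, both due to others. The first is the signature with coefficients in an indefinite flat bundle [A1], [Lus], [Me], which Gromov [G3] used to bound from below the number of cells of a manifold. The second is that twisting by a representation only rescales $L^2$-Betti numbers. This was asked by Lück and proved in [BJ] and [KiS] for sofic and locally indicable groups respectively.

In Section 1 we prove the form of the second fact that we need, by a $p$-adic argument in the style of [BLLS], and deduce a signature inequality. Theorem 0.1 and its corollaries are proved in Section 2. In Section 3 we prove Theorem 0.4 and extend all the results to sofic groups.

## Section 1

Let $\rho:\Gamma\to GL_r(\mathbb C)$ be a representation, and let $W$ be the corresponding flat bundle over $M$. For a subgroup $\Delta$ of finite index in $\Gamma$, denote by $M_\Delta$ the corresponding finite covering of $M$. We write $W$ also for its pullback to $M_\Delta$.

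We shall use the following three results.

(a) (Lück [L1], [L2, Chapter 13]) If $\Delta_i$ is a decreasing sequence of normal subgroups of finite index with trivial intersection, then
$$\frac{\dim H_m(M_{\Delta_i};\mathbb Q)}{[\Gamma:\Delta_i]}\longrightarrow b_m^{(2)}(M;\Gamma).$$

(b) (Lazard; cf. [DDMS]) A closed subgroup of the product of a finite group with $GL_r(\mathbb Z_p)$ has arbitrarily small open normal uniform pro-$p$ subgroups $U$. For such $U$, the completed group ring $\Lambda=\mathbb Z_p[[U]]$ is a Noetherian local domain of finite global dimension. Consequently every finitely generated $\Lambda$-module $A$ has a finite free resolution, and $\operatorname{rank}_\Lambda A$ is the alternating sum of the ranks in it.

(c) (Harris [H]; cf. [BLLS]) Let $U_k=U^{p^k}$, and let $A_{U_k}$ denote the coinvariants of $A$. Then
$$\frac{\dim_{\mathbb Q_p}(\mathbb Q_p\otimes A_{U_k})}{[U:U_k]}\longrightarrow\operatorname{rank}_\Lambda A .$$

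PROPOSITION 1.1. *There is a sequence of subgroups $\Delta_i$ of finite index in $\Gamma$ such that*
$$\frac{\dim H_m(M_{\Delta_i};W)}{[\Gamma:\Delta_i]}\longrightarrow r\,b_m^{(2)}(M;\Gamma).$$

*Proof.* We claim that, given a normal subgroup $\Delta$ of finite index and $\epsilon>0$, there is a normal subgroup $\Delta'\subset\Delta$ of finite index in $\Gamma$ with
$$\big|\dim H_m(M_{\Delta'};W)-r\dim H_m(M_{\Delta'};\mathbb Q)\big|\le\epsilon\,[\Gamma:\Delta'].\tag{1.1}$$
Since $\Gamma$ is countable and residually finite, repeated use of the claim with $\epsilon\to0$ produces a decreasing sequence with trivial intersection. The proposition then follows from (a).

The group $\Gamma$ is finitely generated. Hence the entries of $\rho$ lie in the ring generated by finitely many complex numbers. By Cassels' theorem [Ca], the field they generate embeds in some $\mathbb Q_p$ in such a way that these numbers become $p$-adic integers. Dimensions of homology groups do not change under field extension. We may therefore regard $\rho$ as a representation on $P=\mathbb Z_p^r$.

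Let $H$ be the closure of the image of $\Gamma$ in $(\Gamma/\Delta)\times GL_r(\mathbb Z_p)$. By (b), choose an open normal uniform subgroup $U$ of $H$ contained in the second factor. Let $\Delta(k)\subset\Delta$ be the preimage of $U_k$ in $\Gamma$. It is normal, of index $[H:U][U:U_k]$.

Fix a triangulation of $M$ and put
$$C_*=\varprojlim_k C_*(M_{\Delta(k)};\mathbb Z_p).$$
This is a complex of finitely generated free $\Lambda$-modules. Let $U$ act diagonally on $C_*\otimes_{\mathbb Z_p}P$. The $U_k$-coinvariants of $C_*$ and of $C_*\otimes P$ are the chain complexes of $M_{\Delta(k)}$ with coefficients in $\mathbb Z_p$ and in $P$ respectively.

The map $g\otimes v\mapsto g\otimes g^{-1}v$ shows that $\Lambda\otimes P$, with the diagonal action, is free of rank $r$. The functor $\otimes_{\mathbb Z_p} P$ is exact. Applying it to a finite free resolution gives
$$\operatorname{rank}_\Lambda(A\otimes P)=r\operatorname{rank}_\Lambda A\tag{1.2}$$
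for every finitely generated $A$.

Let $A_j$ be the cokernel of $\partial:C_{j+1}\to C_j$. Cokernels commute with $\otimes P$ and with coinvariants. For a complex of finite-dimensional vector spaces, with the same notation,
$$\dim H_m=\dim A_m+\dim A_{m-1}-\dim C_{m-1}.$$
So by (c) and (1.2), as $k\to\infty$,
$$\frac{\dim H_m(M_{\Delta(k)};\mathbb Q)}{[U:U_k]}\to\beta,\qquad \frac{\dim H_m(M_{\Delta(k)};W)}{[U:U_k]}\to r\beta,$$
where $\beta=\operatorname{rank}_\Lambda A_m+\operatorname{rank}_\Lambda A_{m-1}-\operatorname{rank}_\Lambda C_{m-1}$. Thus $\Delta'=\Delta(k)$ satisfies (1.1) for large $k$. $\square$

Now suppose that $W$ has a parallel nondegenerate Hermitian form $h$, possibly indefinite. Split $W=W^+\oplus W^-$ orthogonally into a positive and a negative subbundle. Set
$$s(W)=2^m\big\langle \operatorname{ch}(W^+-W^-)\,\hat L(M),[M]\big\rangle ,$$
where $\hat L(M)=1+\frac1{12}p_1(M)+\cdots$ is the multiplicative class belonging to the series $\frac{x/2}{\tanh(x/2)}$.

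The twisted signature theorem ([A1], [Lus], [Me]) states that, up to sign, $s(W)$ is the signature of the Hermitian form
$$(a,b)\mapsto i^{m^2}\int_M h(a\wedge b)$$
on $H^m(M;W)$.

PROPOSITION 1.2. $\ |s(W)|\le r\, b_m^{(2)}(M;\Gamma)$.

*Proof.* Being a characteristic number, $s(W)$ is multiplied by the degree under finite coverings. Apply the twisted signature theorem and Poincaré duality on $M_{\Delta_i}$. This gives
$$[\Gamma:\Delta_i]\,|s(W)|\le\dim H^m(M_{\Delta_i};W)=\dim H_m(M_{\Delta_i};W).$$
Divide by $[\Gamma:\Delta_i]$ and use Proposition 1.1. $\square$

If $\operatorname{ch}(W^+-W^-)$ has no components in degrees below $2m$, the Pontryagin classes of $M$ drop out, and we obtain
$$2^m\,\big|\langle\operatorname{ch}_m(W^+-W^-),[M]\rangle\big|\le r\,b_m^{(2)}(M;\Gamma).\tag{1.3}$$

## Section 2

In this section we choose $W$ so that (1.3) becomes a bound for an Euler number. We begin with a reduction.

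*Remark* 2.1. Passing to a subgroup of index $d$ in $\Gamma$ multiplies every characteristic number by $d$, and also $b_m^{(2)}(M;\Gamma)$. So we are free to replace $M$ by $M_\Delta$.

In particular, let $G'\to G$ be a surjective homomorphism of linear groups with finite kernel. We may assume that a given holonomy $\Gamma\to G$ lifts to $G'$. Indeed, the preimage in $G'$ of the holonomy group is finitely generated and linear. By Selberg's lemma it has a torsion-free subgroup of finite index. That subgroup meets the kernel trivially, so it maps isomorphically onto a subgroup of finite index of the holonomy group.

*Proof of Theorem* 0.1(1). By Remark 2.1 we may assume that the holonomy of $E$ lifts to the identity component of $\mathrm{Spin}(2m,q)$.

Let $S=S^+\oplus S^-$ be the complex spinor module of $\mathbb R^{2m}$, of dimension $2^m$. Its Clifford generators $\gamma_1,\dots,\gamma_{2m}$ are self-adjoint, with square $1$. The involution $J_0=i^m\gamma_1\cdots\gamma_{2m}$ is self-adjoint, anticommutes with each $\gamma_k$, and has eigenspaces $S^\pm$. Let $S'$ be a nonzero complex Clifford module with $q$ skew-adjoint generators $\delta_1,\dots,\delta_q$ of square $-1$.

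The operators $\gamma_k\otimes1$ and $J_0\otimes\delta_l$ make $S\otimes S'$ a Clifford module for $\mathbb R^{2m,q}$. Put
$$J=J_0\otimes 1,\qquad h(u,v)=(Ju,v).$$
The operators $\gamma_k\otimes1$ are self-adjoint and anticommute with $J$. The operators $J_0\otimes\delta_l$ are skew-adjoint and commute with $J$. Hence all of them are skew with respect to $h$, and so is the product of any two distinct ones. These products span the Lie algebra of the spin group. Therefore the identity component of the spin group preserves $h$.

We obtain a flat Hermitian bundle $W$ of rank $r=2^m\dim S'$. The splitting $E=E^+\oplus E^-$ reduces its structure group to the image of $\mathrm{Spin}(2m)\times\mathrm{Spin}(q)$. This group preserves the subspaces $S^\pm\otimes S'$, on which $h$ is definite of opposite signs, and they define $W^\pm$. If $x_1,\dots,x_m$ are the formal roots of $E^+$, so that $x_1\cdots x_m$ is its Euler class, then
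$$\operatorname{ch}(W^+-W^-)=\pm\prod_{k=1}^m\big(e^{x_k/2}-e^{-x_k/2}\big)\cdot\big(\dim S'+\text{terms of positive degree}\big).$$
The lowest term is $\pm(\dim S')\,x_1\cdots x_m$. So (1.3) reads
$$2^m\dim S'\cdot|e(E^+)|\le 2^m\dim S'\cdot b_m^{(2)}(M;\Gamma),$$
which is the required inequality.

Now let $N$ be a closed oriented locally symmetric space of noncompact type, of dimension $2m$. Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be the Lie algebra of the isometry group of its universal covering. The adjoint action of $\pi_1N$ on $\mathfrak g$ defines a flat bundle $E_N$, on which the Killing form is parallel. This form is positive on $\mathfrak p$ and negative on $\mathfrak k$, so $E_N^+\cong TN$.

The group $\pi_1N$ is finitely generated and linear, hence residually finite. By [Bo], its $L^2$-Betti numbers vanish outside degree $m$. Thus
$$|e(E_N^+)|=|\chi(N)|=b_m^{(2)}(N).\qquad\square$$

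*Proof of Theorem* 0.1(2). Multiplying the holonomy by $\det^{-1/2m}$ does not change the underlying oriented bundle. So we may assume the holonomy lies in $SL_{2m}(\mathbb R)$.

The wedge product is then a parallel, nondegenerate, $(-1)^m$-symmetric form $B$ on $\Lambda^m\xi$. Hence
$$h(a,b)=i^{m^2}B(a,\bar b)$$
is a parallel Hermitian form on $W=\Lambda^m\xi\otimes\mathbb C$. The rank of $W$ is $r=\binom{2m}m$.

Choose a metric on $\xi$ with the same volume form. Let $\tau$ be the involution of $\Lambda^*\xi\otimes\mathbb C$ given by the suitably normalized Hodge star, as in [AS, §6]. Then $W^\pm$ are the eigenbundles of $\tau$ in $W$. For $j<m$, the involution interchanges $\Lambda^j$ and $\Lambda^{2m-j}$, so its two eigenbundles in their sum are isomorphic. We may therefore compute $W^+-W^-$ on the whole exterior algebra. If $x_k$ are the formal roots of $\xi$, the computation in [AS, §6] gives
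$$\operatorname{ch}(W^+-W^-)=\pm\prod_{k=1}^m\big(e^{x_k}-e^{-x_k}\big).$$
The lowest term is $\pm2^mx_1\cdots x_m$. So (1.3) becomes
$$4^m|e(\xi)|\le\binom{2m}m\,b_m^{(2)}(M;\Gamma).\qquad\square$$

*Proof of Corollary* 0.2. Apply Theorem 0.1(1) to $f^*E_N$, with $\Gamma=\pi_1M$. Its positive part is $f^*TN$, whose Euler number is $\deg f\cdot\chi(N)$. If $f$ is a covering, then $M$ is locally symmetric and both sides equal $|\chi(M)|$. $\square$

*Proof of Corollary* 0.3. Let $o$ be the sum of the $b_j^{(2)}(M)$ with $j\not\equiv m$ (mod 2). The $L^2$ Euler–Poincaré formula [L2] gives $(-1)^m\chi(M)\ge b_m^{(2)}(M)-o$. Hence
$$b_m^{(2)}(M)\le|\chi(M)|+o.\tag{2.1}$$
Theorem 0.1(2), applied to $\xi=TM$, now gives $|\chi(M)|\le c_m(|\chi(M)|+o)$. Since $c_m<1$, the corollary follows. $\square$

Suppose $\pi_1M$ is residually finite and $o=0$. By (2.1), our inequalities then take their classical shape:
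$$|e(E^+)|\le|\chi(M)|,\qquad |e(\xi)|\le c_m|\chi(M)|,\qquad|\deg f|\,|\chi(N)|\le|\chi(M)|.\tag{2.2}$$
In particular, if $\chi(M)\neq0$, then $TM$ has no flat connection. Here are some cases in which (2.2) holds, always with $\pi_1M$ residually finite.

- $M$ is locally symmetric of noncompact type, of any rank [Bo].

- $M$ is Kähler with nonpositive sectional curvature, since then $o=0$ by [CX], [JZ].

- $M$ is any 4-manifold, aspherical or not, with $b_1^{(2)}(\pi_1M)=0$. Here $o=2b_1^{(2)}(\pi_1M)$ by Poincaré duality. The condition holds, for example, when $\pi_1M$ has an infinite amenable normal subgroup, or has property (T).

- $M$ is any compact Kähler surface. By the previous case we may assume $b_1^{(2)}(\pi_1M)>0$. Then $\pi_1M$ is commensurable with a surface group [G2], so $H^4(\pi_1M;\mathbb Q)=0$. The Euler classes in (2.2) are pulled back from this cohomology group, and the three left sides vanish.

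*Example.* Suppose $M$ is a closed spacelike $2m$-dimensional submanifold of a manifold modelled on
$$\mathbb H^{2m,q-1}=\{x\in\mathbb R^{2m,q}:\langle x,x\rangle=-1\}.$$
The ambient flat $\mathbb R^{2m,q}$-bundle has positive part $TM$. So, under the hypotheses of (2.2), its holonomy maximizes $|e(E^+)|$ among all representations of $\pi_1M$ in $O(2m,q)$ with $E^+$ oriented. For $m=q=1$ these are the Fuchsian representations.

*Example.* The right side of Corollary 0.3 cannot be replaced by zero. Let $\Sigma$ be the closed oriented surface of genus 3. The connected sum of $\Sigma\times\Sigma$ with six copies of $S^1\times S^3$ has a flat tangent bundle (cf. [Sm]). It has $\chi=4$ and $b_1^{(2)}=6$. In dimension four, Corollary 0.3 reads $|\chi|\le\frac65b_1^{(2)}$.

## Section 3

We now turn to a general connected semisimple linear group $G$, and prove Theorem 0.4.

Let $G_{\mathbb C}$ be the simply connected complex group whose Lie algebra is the complexification of that of $G$. Its group of real points is connected and covers $G$ with finite kernel. By Remark 2.1 we may assume that $G$ is this group of real points.

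Let $\theta$ be a Cartan involution, extended holomorphically to $G_{\mathbb C}$, and write $\mathfrak g=\mathfrak k\oplus\mathfrak p$. The fixed group of $\theta$ in $G$ is a maximal compact subgroup $K$. The fixed group $K_{\mathbb C}$ in $G_{\mathbb C}$ is connected, by Steinberg's theorem, and is the complexification of $K$. We identify $H^{2m}(BG;\mathbb C)=H^{2m}(BK;\mathbb C)$ with the space of $K_{\mathbb C}$-invariant polynomials of degree $m$ on $\mathfrak k_{\mathbb C}$.

Let $V$ be a finite-dimensional algebraic representation of the reductive group
$$G^+=G_{\mathbb C}\rtimes\langle\theta\rangle.$$
Choose a positive inner product on $V$ invariant under $\theta$ and under the compact form with Lie algebra $\mathfrak k\oplus i\mathfrak p$. Elements of $\mathfrak k$ are then skew-adjoint and commute with $\theta$. Elements of $\mathfrak p$ are self-adjoint and anticommute with $\theta$. Hence $h(u,v)=(\theta u,v)$ is a $G$-invariant Hermitian form.

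A flat $G$-bundle $P$ thus gives a flat Hermitian bundle $W_V$. After a reduction of $P$ to $K$, the subbundles $W_V^\pm$ are associated with the eigenspaces of $\theta$. So $\operatorname{ch}(W_V^+-W_V^-)$ is the characteristic class of $P$ defined by the invariant power series
$$t_V(x)=\operatorname{tr}(\theta e^x\,|\,V),\qquad x\in\mathfrak k_{\mathbb C},$$
with the usual normalization of Chern–Weil theory.

PROPOSITION 3.1. *For every $K_{\mathbb C}$-invariant polynomial $c$ on $\mathfrak k_{\mathbb C}$ of degree $m$, there are finitely many representations $V_j$ of $G^+$ and numbers $a_j$ such that*
$$\sum_j a_j\,t_{V_j}(x)=c(x)+O(|x|^{m+1}).$$

*Proof.* Let $G_{\mathbb C}$ act by conjugation on the coset $Y=G_{\mathbb C}\theta$. The element $\theta$ has finite order, so it is semisimple and its orbit is closed. Its stabilizer is $K_{\mathbb C}$. The tangent space of the orbit corresponds to $(1-\theta)\mathfrak g_{\mathbb C}=\mathfrak p_{\mathbb C}$. Hence $\theta K_{\mathbb C}$ is a $K_{\mathbb C}$-invariant transversal to the orbit.

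By Luna's slice theorem [Lu], the map
$$\theta K_{\mathbb C}/\!/K_{\mathbb C}\to Y/\!/G_{\mathbb C}$$
is étale at the image of $\theta$. In exponential coordinates, the completed local ring of the source is $\mathbb C[[\mathfrak k_{\mathbb C}]]^{K_{\mathbb C}}$. So there is a $G_{\mathbb C}$-invariant regular function $F$ on $Y$ with
$$F(\theta e^x)=c(x)+O(|x|^{m+1}).$$

The function $F$ is also invariant under conjugation by $\theta$, because
$$\theta(g\theta)\theta^{-1}=g^{-1}(g\theta)g.$$
Extend $F$ by zero on the identity component of $G^+$. The result is a regular class function on a reductive group, hence a finite linear combination of characters. $\square$

Since $\hat L(M)$ has constant term $1$, Proposition 3.1 gives
$$\langle c(P),[M]\rangle=2^{-m}\sum_j a_j\,s(W_{V_j}).$$
By Proposition 1.2, Theorem 0.4 holds with
$$C=2^{-m}\sum_j|a_j|\dim V_j.$$
This completes the proof.

Theorem 0.4 does not follow from the bound by simplicial volume. For instance, a product of two closed hyperbolic 3-manifolds has positive simplicial volume, while all its $L^2$-Betti numbers vanish.

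Finally we weaken the hypothesis on $\Gamma$.

*Remark* 3.2. Theorems 0.1 and 0.4 and Corollaries 0.2 and 0.3 remain true with "sofic" in place of "residually finite". Residual finiteness entered their proofs only through Proposition 1.2, so it suffices to prove that proposition for sofic $\Gamma$.

Boschheidgen and Jaikin-Zapirain [BJ] prove the following. Let $\Gamma$ be sofic and let $\rho:\Gamma\to GL_r(\mathbb C)$ be a representation. Then replacing each $\gamma$ by $\rho(\gamma)\gamma$ in a matrix over $\mathbb C\Gamma$ multiplies its von Neumann rank by $r$.

Apply this to the boundary matrices of the $\Gamma$-covering of $M$. By the $L^2$ de Rham theorem for flat bundles [Shu], the space $\mathcal H^m$ of $W$-valued $L^2$ harmonic $m$-forms on this covering has $\Gamma$-dimension $r\,b_m^{(2)}(M;\Gamma)$.

The number $\pm s(W)$ is the index of the twisted signature operator on $M$. By Atiyah's theorem [A2], it is also the $\Gamma$-index of that operator on the covering. The grading involution of the operator interchanges the harmonic forms of degrees $j$ and $2m-j$. So the $\Gamma$-index is the $\Gamma$-trace of this involution on $\mathcal H^m$. Its absolute value is at most $\dim_\Gamma\mathcal H^m=r\,b_m^{(2)}(M;\Gamma)$, as required.
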